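\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=30mm,vmargin=25mm]{geometry}
\usepackage{amssymb,enumerate}

\newtheorem{te}{Theorem}[section]
\newtheorem{p}[te]{Proposition}
\newtheorem{lemma}[te]{Lemma}
\newtheorem{cor}[te]{Corollary}
\newtheorem{qu}[te]{Question}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[te]{Example}
\newtheorem{ob}[te]{Observation}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ee}{\mathcal{E}}
\newcommand{\aaa}{\mathcal{A}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Unstable hyperbolic $3$-manifold groups]{Redundant constraints and unstable hyperbolic $3$-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic $3$-manifolds whose fundamental groups are not stable in permutations, even if arbitrarily many points may be added. There are also examples with one cusp, and every group commensurable with an example is unstable in the same strong sense. The proof uses a constraint that repairs itself: a finitely generated subgroup whose triviality at a point follows from its triviality at most neighbouring points. We realise this constraint by drawing an erasure-correcting code on the boundary of a handlebody.
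\end{abstract}
\maketitle

\section{Introduction}

For permutations $\sigma,\sigma'$ of a finite set $X$, let $d_H(\sigma,\sigma')$ be the proportion of points at which they differ. A group is \emph{stable in permutations} if permutations that nearly satisfy its relations are always $d_H$-close to permutations that satisfy them exactly. It is \emph{flexibly stable} if this can be achieved after adding a small proportion of new points, and \emph{very flexibly stable} if it can be achieved after adding any finite number of them.

As an example, take a closed orientable surface $\Sigma$ of genus at least two, an automorphism $\phi$ of $\pi_1\Sigma$, and the equations
\[txt^{-1}=\phi(x),\qquad x\in\pi_1\Sigma.\]
The group $\pi_1\Sigma$ is flexibly stable, by a theorem of Lazarovich, Levit and Minsky~\cite{LLM}. If $\phi$ is the identity, the equations define $\pi_1\Sigma\times\zz$, which is not very flexibly stable, by a theorem of Ioana~\cite{Io}. If $\phi$ is pseudo-Anosov, they define the fundamental group of a closed hyperbolic $3$-manifold.

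Are fundamental groups of hyperbolic $3$-manifolds stable in permutations? To our knowledge, this was undecided for every hyperbolic $3$-manifold of finite volume, and for each of the three notions. We answer it in the negative.

\begin{te}[Theorem~\ref{te:main} and Corollary~\ref{cor:comm}]\label{te:intro}
There are infinitely many closed orientable hyperbolic $3$-manifolds $M$ such that no group commensurable with $\pi_1M$ is very flexibly stable in permutations. The same holds for hyperbolic $3$-manifolds of finite volume with one cusp.
\end{te}

In particular, the equations above are unstable for some pseudo-Anosov $\phi$.

The known results on related groups point in both directions. Virtually polycyclic groups~\cite{BLT} and virtually free groups~\cite{LL} are stable, and so are many amalgams over finite subgroups~\cite{AP}; see also~\cite{GS}. Fournier-Facio and Willett~\cite{FW} show that $3$-manifold groups are very flexibly stable in the unitary setting, for the Hilbert--Schmidt norm. Theorem~\ref{te:intro} shows that their result has no analogue for permutations.

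On the negative side, some small cancellation groups are not flexibly stable~\cite{BL}. The usual way to obtain such examples is to lift instability from a quotient by a finitely generated normal subgroup. This method does not apply to a hyperbolic $3$-manifold group, because its infinite proper quotients with finitely generated kernel are virtually cyclic. Nor does such a group contain $\ff_2\times\zz$, as Ioana's examples do.

Our argument bears some resemblance to the work of Arzhantseva and P\u aunescu~\cite{AP} on action traces and constraint stability. An action trace measures the common fixed set of finitely many group elements. A constraint prescribes the corrected action on a subgroup. In~\cite{AP}, a constraint on an edge group is extended to a vertex group, and this proves stability of amalgams. We use constraints to prove instability. We arrange that the trivial constraint on \emph{most} edge groups forces the trivial constraint on the vertex group. This property, which we call \emph{redundancy}, replaces finite generation of the kernel.

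\begin{te}[Theorem~\ref{te:criterion}]
There are a finite set $I$ and an integer $k$ such that no $(I,k)$-redundant group is very flexibly stable in permutations.
\end{te}

See Definition~\ref{de:red} for the terminology. The second ingredient is topological: we build a hyperbolic $3$-manifold with $(I,k)$-redundant fundamental group by gluing the faces of a single handlebody.

Several ideas are borrowed. The type of almost action that we use, and the control of all powers of one generator by expansion, come from Ioana's treatment of direct products~\cite{Io}; see~\cite{KT} for a related argument. Removing errors one at a time on an expander is the decoding method of Sipser and Spielman~\cite{SS}. Lemma~\ref{lem:select} is a variant of the selective families of~\cite{KG,CMS}. Gluing by high powers of pseudo-Anosov maps is a standard way to obtain hyperbolic manifolds; see for instance~\cite{So}.

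Section~\ref{sec:prel} collects definitions and quoted results. Section~\ref{sec:red} introduces redundancy and proves that it implies instability. We construct the handlebody in Section~\ref{sec:handle} and the manifolds in Section~\ref{sec:ex}. Section~\ref{sec:open} treats commensurability and lists what remains open.

\section{Preliminaries}\label{sec:prel}

\subsection{Almost actions and their corrections}

\begin{de}[Almost action / correction]
An \emph{almost action} of a countable group $\Gamma$ is a sequence of maps $\theta_n\colon\Gamma\to\Sym(X_n)$, with $X_n$ finite, such that $d_H(\theta_n(\gamma\delta),\theta_n(\gamma)\theta_n(\delta))\to0$ for all $\gamma,\delta\in\Gamma$. A \emph{correction} is a sequence of $\Gamma$-sets $Z_n\supseteq X_n$ such that
\[|\{x\in X_n:\gamma x\neq\theta_n(\gamma)x\}|=o(|X_n|)\quad\text{for every }\gamma\in\Gamma.\]
The group $\Gamma$ is \emph{stable}, \emph{flexibly stable}, or \emph{very flexibly stable} in permutations if every almost action has a correction with $Z_n=X_n$, with $|Z_n|/|X_n|\to1$, or with $Z_n$ finite, respectively.
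\end{de}

Each of these properties implies the next one. For a $\Gamma$-set $Z$ and a subgroup $G\leqslant\Gamma$, we write $Z^G$ for the set of points fixed by all of $G$.

Following~\cite{AP}, the \emph{action trace} $Tr_\theta(A)$ of a finite set $A\subseteq\Gamma$ is the limiting proportion of points of $X_n$ fixed by $\theta_n(\gamma)$ for all $\gamma\in A$.

\begin{ob}\label{ob:trace}
Suppose that $A$ generates $G$ and $Tr_\theta(A)=1$. Then, in any correction, all but $o(|X_n|)$ points of $X_n$ lie in $Z_n^G$. Thus, outside a small set, the correction obeys the trivial constraint on the whole of $G$. If $G$ is normal, then $Z_n^G$ is a $\Gamma/G$-set. This is why stability passes to quotients by finitely generated normal subgroups~\cite{BLT}.
\end{ob}

\subsection{Three-manifolds}

Let $V$ be a handlebody of positive genus, and let $\ee\subseteq\partial V$ be a compact surface whose components are $\pi_1$-injective in $V$ and are not discs. A properly embedded annulus with boundary in $\ee$ is \emph{essential} in $(V,\ee)$ if it is $\pi_1$-injective and is not homotopic into $\ee$ relative to its boundary. We use the following case of the characteristic pair theorem.

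\begin{te}[\cite{JS,Jo}]\label{te:JSJ}
There is a pair $(\Sigma,\Phi)\subseteq(V,\ee)$, with $\Phi$ a $\pi_1$-injective subsurface of $\ee$, having the following properties.
\begin{enumerate}[(i)]
\item Each component is an interval bundle with its horizontal boundary, or a Seifert fibred manifold with a union of fibred annuli and tori.
\item Every essential annulus in $(V,\ee)$ is homotopic into $(\Sigma,\Phi)$ as a map of pairs.
\end{enumerate}
\end{te}

\begin{te}[Thurston~\cite{Th}]\label{te:Th}
Let $N$ be a compact orientable irreducible $3$-manifold whose boundary is a non-empty union of tori. Suppose that $N$ is not Seifert fibred and that every incompressible torus in $N$ is boundary parallel. Then the interior of $N$ has a complete hyperbolic metric of finite volume.

The same is true after Dehn filling some of the boundary tori, provided that finitely many slopes are avoided on each. As the filling slopes tend to infinity, the cores of the solid tori become arbitrarily short geodesics.
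\end{te}

The \emph{curve graph} of a surface has as vertices the isotopy classes of essential non-peripheral simple closed curves, with edges given by disjointness.

\begin{te}[Masur--Minsky~\cite{MM}]\label{te:MM}
Let $E$ be a compact orientable surface of genus $g$ with $r$ boundary circles, where $3g+r\geqslant5$. For every pseudo-Anosov map $\psi$ of $E$ and every vertex $c$ of the curve graph, the distance from $c$ to $\psi^N(c)$ tends to infinity with $N$.
\end{te}

\subsection{Selective families}

\begin{lemma}\label{lem:select}
Let $I$ be a set of sufficiently large finite cardinality $d$, and put $k=\lfloor d/(\log d)^3\rfloor$. There are subsets $J_i\subseteq I$, $i\in I$, with $J_i\not\subseteq\{i\}$ and with the following property. Whenever $\emptyset\neq B'\subseteq B\subseteq I$ and $|B|\leqslant k$, there is $j\notin B$ such that $|J_j\cap B'|=1$.
\end{lemma}
\begin{proof}
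Let $L=\lceil\log_2d\rceil$. Choose the sets $J_j$ independently, as follows: pick $s\in\{1,\ldots,L\}$ uniformly, then include each element of $I$ independently with probability $2^{-s}$.

Fix $B'$ of size $b$, where $1\leqslant b\leqslant k$. For the value of $s$ with $2^{s-1}\leqslant b<2^s$, the conditional probability that $|J_j\cap B'|=1$ is
\[b2^{-s}(1-2^{-s})^{b-1}\geqslant\frac1{2e}>\frac16.\]
So the number of $j$ with $|J_j\cap B'|=1$ is binomial, with mean at least $d/(6L)\geqslant2k$. By Chernoff's bound, it is at most $k$ with probability at most $\exp(-d/(48L))$. There are at most $d^k\leqslant\exp(d/(\log d)^2)$ sets $B'$. Hence, for large $d$, some choice gives more than $k$ such indices $j$ for every $B'$, and one of them lies outside $B$.

An index $j\notin B$ with $|J_j\cap B'|=1$ satisfies $J_j\not\subseteq\{j\}$. We may therefore replace each $J_i$ contained in $\{i\}$ by $I$.
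\end{proof}

\section{Redundant constraints}\label{sec:red}

Let $I$ be a finite set with a fixed-point-free involution $i\mapsto\bar i$. Let $\ff_I$ be the free group $\langle y_i\ (i\in I)\mid y_{\bar i}=y_i^{-1}\rangle$.

\subsection{Definition and the local rule}

\begin{de}[Redundant group]\label{de:red}
A group $\Gamma$ is \emph{$(I,k)$-redundant} if it has a finitely generated subgroup $G$, subgroups $G_-\leqslant G$ and $G_i\leqslant G$, and elements $t$ and $g_i$ ($i\in I$), such that:
\begin{enumerate}[(R1)]
\item there is a homomorphism $\pi\colon\Gamma\to\ff_I\times\zz$ that is trivial on $G$, with $\pi(g_i)=(y_i,0)$ and $\pi(t)=(1,1)$;
\item $G_-\leqslant tGt^{-1}$, and $G_i\leqslant g_i^{-1}Gg_i$ for every $i\in I$;
\item $g_it\in G\,t\,G\,g_i\,G$ for every $i\in I$;
\item $G=\langle G_-,\ G_i\ (i\notin B)\rangle$ for every $B\subseteq I$ with $|B|\leqslant k$.
\end{enumerate}
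\end{de}

\begin{ex}
The group $\ff_I\times\zz$ is $(I,k)$-redundant, with $G$ trivial. In general $G$ is not normal, and the kernel of $\pi$ need not be finitely generated.
\end{ex}

\begin{lemma}[Local rule]\label{lem:local}
Let $\Gamma$ be $(I,k)$-redundant, let $Z$ be a $\Gamma$-set, and let $z\in Z^G$. Call $i\in I$ \emph{good at $z$} if $g_iz\in Z^G$ and $tg_iz\in Z^G$.
\begin{enumerate}[(i)]
\item If $i$ is good at $z$, then $g_itz=tg_iz$.
\item If all but at most $k$ indices are good at $z$, then $tz\in Z^G$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (R3), $g_it=\gamma_1t\gamma_2g_i\gamma_3$ with $\gamma_1,\gamma_2,\gamma_3\in G$. If $i$ is good, then $\gamma_3$ fixes $z$, $\gamma_2$ fixes $g_iz$, and $\gamma_1$ fixes $tg_iz$. This proves (i).

By (R2), $G_-$ fixes $tz$. If $i$ is good, then $g_itz\in Z^G$ by (i), so $G_i$ fixes $tz$, again by (R2). Now (ii) follows from (R4).
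\end{proof}

\subsection{The almost action}\label{sec:param}

Let $\Omega$ be a finite symmetric generating set of $SL_3(\zz)$ containing the identity. For a prime $p\geqslant5$, let $X_p=SL_3(\zz/p\zz)$. By property (T), there is $\lambda<1$, independent of $p$, such that averaging over left multiplication by $\Omega$ has norm at most $\lambda$ on the functions of mean zero in $\ell^2(X_p)$; see~\cite{Lu}.

For $m\geqslant1$, put
\[I_0=\Omega^m\times\{\pm1\},\qquad I=I_0\sqcup\{*,\bar*\},\qquad d_0=|I_0|,\qquad d=|I|.\]
On $I_0$, the involution changes the sign. Put
\[k=\Big\lfloor\frac{d}{(\log d)^3}\Big\rfloor,\qquad \ve=\frac{k}{200\,d}.\]
As $m$ grows, $\lambda^m$ decays exponentially, while $\ve$ has order $m^{-3}$. We fix $m$ so large that $\lambda^m\leqslant\ve$, that $k\geqslant8$, and that Lemma~\ref{lem:select} applies. \emph{The data $I$, $d$, $k$, $\ve$ are fixed for the rest of the paper.}

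Write $X=X_p$ and $n=|X|$. For $i=(\omega_1,\ldots,\omega_m,\pm1)\in I_0$, let $\rho_i\in\Sym(X)$ be left multiplication by $(\omega_1\cdots\omega_m)^{\pm1}$. For $Y,Y'\subseteq X$, put
\[e(Y,Y')=|\{(x,i)\in Y\times I_0:\rho_ix\in Y'\}|.\]

\begin{lemma}\label{lem:exp}
If $|Y|\leqslant12\ve n$, then $e(Y,Y)\leqslant k|Y|/10$ and $e(X\setminus Y,Y)\geqslant d_0|Y|/2$.
\end{lemma}
\begin{proof}
The average of the $\rho_i$, $i\in I_0$, has norm at most $\ve$ on the functions of mean zero. Splitting the indicator function of $Y$ into its constant and mean zero parts gives
\[e(Y,Y)\leqslant d_0\big(|Y|/n+\ve\big)|Y|\leqslant13\ve d_0|Y|.\]
Both claims follow, since $e(X\setminus Y,Y)=d_0|Y|-e(Y,Y)$.
\end{proof}

Let $\tau$ be right multiplication by a fixed elementary matrix of order $p$. It commutes with every $\rho_i$, $i\in I_0$, and all its cycles have length $p$. Put $\ell=(p-1)/2$. Write each cycle of $\tau$ as $(x_0\,x_1\ldots x_{p-1})$, and let $\beta$ act on its points as the shorter cycle $(x_0\,x_1\ldots x_{\ell-1})$. Then
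\begin{equation}\label{eq:beta}
d_H(\beta\tau,\tau\beta)=\frac3p,\qquad d_H(\beta\tau^\ell,\tau^\ell\beta)=\frac{p-1}p.
\end{equation}
Put $\rho_*=\beta$ and $\rho_{\bar*}=\beta^{-1}$, and define $\rho\colon\ff_I\to\Sym(X)$ by $\rho(y_i)=\rho_i$.

Given an $(I,k)$-redundant group $\Gamma$, set
\[\theta_p(\gamma)=\rho(w)\tau^j,\qquad\text{where }\pi(\gamma)=(w,j).\]
By~\eqref{eq:beta}, $(\theta_p)_p$ is an almost action of $\Gamma$. Its action trace equals $1$ on every finite subset of $G$.

\subsection{Redundancy implies instability}

\begin{te}\label{te:criterion}
Let $\Gamma$ be a countable $(I,k)$-redundant group. Then $(\theta_p)_p$ has no correction, even by infinite $\Gamma$-sets. In particular, $\Gamma$ is not very flexibly stable in permutations.
\end{te}
\begin{proof}
Suppose that a correction exists. By Observation~\ref{ob:trace}, for large $p$ there are a $\Gamma$-set $Z\supseteq X$ and a set $D\subseteq X$ with $|D|\leqslant\ve n$ such that
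\begin{equation}\label{eq:D}
x\in Z^G,\qquad tx=\tau x,\qquad g_ix=\rho_ix\quad(i\in I)\qquad\text{for all }x\in X\setminus D.
\end{equation}

\emph{Step 1: enlarging $D$.} Start with $D$. As long as some point $x$ outside the current set has $\rho_ix$ in the current set for more than $k/4$ indices $i\in I_0$, add $x$ to the set. If $D=\emptyset$, nothing is added. Otherwise, $|D|$ additions would produce a set $C'$ with $|C'|=2|D|$ and $e(C',C')>k|C'|/8$, contrary to Lemma~\ref{lem:exp}. So the process ends with a set $C\supseteq D$ such that $|C|\leqslant2\ve n$. Put $U=X\setminus C$. Then
\begin{equation}\label{eq:U}
|\{i\in I_0:\rho_ix\notin U\}|\leqslant k/4\qquad\text{for all }x\in U.
\end{equation}

\emph{Step 2: the induction.} Put $W_j=\{x\in X:t^jx\neq\tau^jx\}$. We prove the following statements for all $j\geqslant0$:
\begin{itemize}
\item[$(a_j)$] $t^jU\subseteq Z^G$;
\item[$(b_j)$] $g_it^jx=t^j\rho_ix$ whenever $i\in I$ and $x,\rho_ix\in U$;
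\item[$(c_j)$] $|W_j|\leqslant10\ve n$.
\end{itemize}
For $j=0$ they follow from~\eqref{eq:D}. Assume that they hold for $j$.

Let $Y=\{x\in U:t^{j+1}x\notin Z^G\}$. If $x\notin W_j$ and $\tau^jx\notin D$, then $t^{j+1}x=\tau^{j+1}x$. If moreover $\tau^{j+1}x\notin D$, then this point lies in $Z^G$. Therefore
\begin{equation}\label{eq:apriori}
|W_{j+1}|\leqslant11\ve n,\qquad|Y|\leqslant12\ve n.
\end{equation}

Let $x\in U$ and $z=t^jx$, so that $z\in Z^G$. If $\rho_ix\in U\setminus Y$, then $g_iz=t^j\rho_ix\in Z^G$ and $tg_iz=t^{j+1}\rho_ix\in Z^G$. Thus
\begin{equation}\label{eq:good}
i\text{ is good at }t^jx\quad\text{whenever }x\in U\text{ and }\rho_ix\in U\setminus Y.
\end{equation}
If $x\in Y$, then more than $k$ indices are not good at $t^jx$, by Lemma~\ref{lem:local}(ii). By~\eqref{eq:U} and~\eqref{eq:good}, at least $k-2-k/4\geqslant k/2$ of them belong to $I_0$ and satisfy $\rho_ix\in Y$. So $e(Y,Y)\geqslant k|Y|/2$. By~\eqref{eq:apriori} and Lemma~\ref{lem:exp}, $Y$ is empty. This is $(a_{j+1})$.

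Now let $i\in I$ and $x,\rho_ix\in U$. Since $Y$ is empty, \eqref{eq:good}, Lemma~\ref{lem:local}(i) and $(b_j)$ give
\[g_it^{j+1}x=tg_it^jx=t^{j+1}\rho_ix.\]
This is $(b_{j+1})$.

Finally, let $i\in I_0$ and $x\notin W_{j+1}$. Suppose that $x,\rho_ix\in U$ and $\tau^{j+1}x\notin D$. Then
\[t^{j+1}\rho_ix=g_it^{j+1}x=g_i\tau^{j+1}x=\rho_i\tau^{j+1}x=\tau^{j+1}\rho_ix,\]
so $\rho_ix\notin W_{j+1}$. It follows that
\[e(X\setminus W_{j+1},W_{j+1})\leqslant d_0(2|C|+|D|)\leqslant5\ve d_0n.\]
By~\eqref{eq:apriori} and Lemma~\ref{lem:exp}, $|W_{j+1}|\leqslant10\ve n$. This is $(c_{j+1})$.

\emph{Step 3: the contradiction.} Suppose that $x$ and $\beta x$ both lie in $U\setminus W_\ell$, and that $\tau^\ell x\notin D$. By~\eqref{eq:D} and $(b_\ell)$,
\[\beta\tau^\ell x=g_*\tau^\ell x=g_*t^\ell x=t^\ell\beta x=\tau^\ell\beta x.\]
At most $2|C|+2|W_\ell|+|D|\leqslant25\ve n$ points are excluded. Hence $d_H(\beta\tau^\ell,\tau^\ell\beta)\leqslant1/8$, contrary to~\eqref{eq:beta}.
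\end{proof}

\section{A handlebody with redundant boundary}\label{sec:handle}

Fix sets $J_i\subseteq I$ as in Lemma~\ref{lem:select}. Fix also $\kappa\in\{0,1\}$, which will be the number of cusps.

\subsection{The construction}

Let $P_0$ be a sphere with $d+\kappa$ holes. Its boundary circles are $c_i$, $i\in I$, together with one more circle $c_0$ if $\kappa=1$. Attach $1$-handles $h_i$, $i\in I$, to $P_0\times[0,1]$ along disjoint discs in the interior of $P_0\times\{1\}$, keeping the result orientable. The top of the resulting manifold is $P_0\times\{1\}$ with $d$ tubes added.

On this surface, draw for each $i\in I$ a graph $K_i$ consisting of:
\begin{itemize}
\item an arc from $c_i\times\{1\}$ to a point $p_i$, running over no handle;
\item a loop $a_i$ at $p_i$, running once over $h_i$ and over no other handle;
\item a loop $b_i$ at $p_i$, crossing $a_i$ transversely at $p_i$, and running once over each $h_l$ with $l\in J_i$ and over no other handle.
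\end{itemize}
The strands on each tube are drawn parallel, disjoint, and in the same direction. In general position, all unwanted intersections are transverse double points in $P_0\times\{1\}$, away from the handles.

For each double point, replace a small disc of $P_0$ around it by a one-holed torus. Inside that torus, redraw the two strands disjointly, with the same endpoints. Let $P$ be the surface obtained from $P_0$ in this way, and put
\[V=(P\times[0,1])\cup\bigcup_{i\in I}h_i.\]
This is a handlebody. Let $S\subseteq\partial V$ be $P\times\{1\}$ with the $d$ tubes added. The graphs $K_i$ are now embedded in $S$ and pairwise disjoint.

A regular neighbourhood $N_i$ of $K_i\cup(c_i\times\{1\})$ in $S$ is a torus with two holes. Its boundary circles are $c_i\times\{1\}$ and a circle that we call $c_i^+$.

\begin{de}[Faces / corners]
The \emph{corners} of $V$ are the circles $c_i^+$ and $c_i^-=c_i\times\{0\}$ for $i\in I$, together with $c_0\times\{0\}$ if $\kappa=1$. They cut $\partial V$ into the following \emph{faces}:
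\begin{itemize}
\item the bottom $P^-=P\times\{0\}$;
\item the sides $T_i=N_i\cup(c_i\times[0,1])$, $i\in I$;
\item the top $P^+$, which is the closure of the rest of $\partial V$.
\end{itemize}
\end{de}

The surface $P^+$ is connected, since each $N_i$ meets the rest of $S$ in a single circle. It has $d+\kappa$ boundary circles, and $\chi(P^+)=\chi(S)+2d=\chi(P)$. Hence $P^+$ is homeomorphic to $P^-$. Each face has at least two corners, and two distinct faces share at most one corner.

From now on, we thicken each corner to a narrow \emph{corner annulus} and shrink the faces accordingly. The union $\ee$ of the faces is then a disjoint union.

\subsection{Generation by most faces}

Choose a base point $o\in P^-$. For each $i\in I$, choose a point $q_i$ on the boundary circle of $T_i$ next to $c_i^-$. Join $o$ to $q_i$ by a \emph{base path} lying in the union of $P^-$ and the corner annulus of $c_i^-$.

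Let $H=\pi_1(V,o)$, let $H_-=\pi_1(P^-,o)$, and let $H_i\leqslant H$ be the image of $\pi_1(T_i,q_i)$ along the base path. Then $H$ is the free product of $H_-$ and the free group on elements $s_i$, $i\in I$, where $s_i$ runs once over $h_i$.

\begin{p}\label{p:gen}
If $B\subseteq I$ and $|B|\leqslant k$, then $H=\langle H_-,\ H_i\ (i\notin B)\rangle$.
\end{p}
\begin{proof}
The loop $a_i$ gives an element of $H_i$ lying in $H_-s_iH_-$. The loop $b_i$ gives an element of $H_i$ that is a product of elements of $H_-$ and of the letters $s_l$, $l\in J_i$, each letter occurring exactly once. This uses only that the parts of $K_i$ outside the handles lie in $P\times[0,1]$, whose fundamental group is $H_-$.

Let $H'$ be the subgroup on the right-hand side, and let $B'=\{l\in I:s_l\notin H'\}$. The loops $a_i$ show that $B'\subseteq B$. If $B'$ is non-empty, Lemma~\ref{lem:select} gives $j\notin B$ such that $J_j\cap B'$ consists of a single index $l$. The element given by $b_j$ lies in $H'$, and so do all its factors other than $s_l$. Hence $s_l\in H'$, a contradiction. So $B'$ is empty and $H'=H$.
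\end{proof}

\subsection{Essential annuli}

\begin{lemma}\label{lem:faces}
The following hold.
\begin{enumerate}[(i)]
\item Every face is $\pi_1$-injective in $V$.
\item The loop $a_i$ is not homologous in $V$ to a cycle in $P^-$, nor to a cycle in $P^+$.
\item No corner is a proper power in $H$. Two distinct corners are not freely homotopic in $V$, with either orientation.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $H_1(V)=H_1(P)\oplus\zz^I$. Write $e_l$ for the basis vectors of $\zz^I$.

A homomorphism between free groups of finite rank that is injective on $H_1$ is injective. Indeed, its image has the same rank as its source, and free groups of finite rank are Hopfian. So for (i) it suffices to work in homology.

The group $H_1(P^-)$ is the first summand of $H_1(V)$, and it does not contain $a_i$. The group $H_1(T_i)$ has basis $c_i,a_i,b_i$. The class $c_i$ is non-zero in $H_1(P)$. The projections of $a_i$ and $b_i$ to $\zz^I$ are $e_i$ and $\sum_{l\in J_i}e_l$, which are independent because $J_i\not\subseteq\{i\}$. So $H_1(T_i)$ injects.

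Now consider $P^+$. The map $H_1(P^+)\to H_1(S)$ is injective, since $H_2(N_i,c_i^+)=0$ for every $i$. The kernel of $H_1(S)\to H_1(V)$ is spanned by the belt circles $m_l$ of the handles $h_l$. Suppose that
\[x+\sum_iu_ia_i=\sum_lv_lm_l\quad\text{in }H_1(S),\qquad x\in H_1(P^+),\quad u_i,v_l\in\zz.\]
Intersecting with $a_j$ gives $v_j=0$ for every $j$. Intersecting with $b_j$ then gives $u_j=0$, and so $x=0$. This completes the proofs of (i) and (ii).

For (iii), the corners $c_i^+$ and $c_i^-$ are both homologous to $\pm c_i$. The boundary circles of $P$ give primitive and pairwise independent classes in $H_1(P)$, as there are at least three of them. It remains to distinguish $c_i^+$ from $c_i^-$.

Kill $H_-$, mapping $H$ onto the free group on the $s_l$. Then $c_i^-$ becomes trivial. The corner $c_i^+$ becomes a conjugate of $[s_i,w_i]^{\pm1}$, where $w_i$ is the product of the $s_l$, $l\in J_i$, in some order. This commutator is non-trivial, again because $J_i\not\subseteq\{i\}$.
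\end{proof}

For a face $E$, let $\aaa(E)$ be the set of vertices of the curve graph of $E$ that occur as boundary components of essential annuli in $(V,\ee)$.

\begin{lemma}\label{lem:annuli}
For every face $E$, the set $\aaa(E)$ is empty or has diameter at most $2$.
\end{lemma}
\begin{proof}
Let $(\Sigma,\Phi)$ be as in Theorem~\ref{te:JSJ}. Every curve in $\aaa(E)$ is homotopic in $E$ into $\Phi\cap E$. If some boundary curve of $\Phi\cap E$ is essential and non-peripheral in $E$, then every curve in $\aaa(E)$ can be made disjoint from it, and we are done.

Otherwise, either $\aaa(E)$ is empty or some component $\Phi_0$ of $\Phi$ is isotopic to $E$. We rule out the second possibility. Since $\chi(\Phi_0)<0$, the surface $\Phi_0$ is part of the horizontal boundary of an interval bundle.

If the bundle is twisted, then a vertical boundary annulus joins two distinct boundary circles of $\Phi_0$. Two distinct corners of $E$ are then freely homotopic, contrary to Lemma~\ref{lem:faces}(iii).

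So the bundle is a product. Its other end $\Phi_1$ lies in a face $E'\neq E$, and $\chi(E')\leqslant\chi(\Phi_1)=\chi(E)$.

If $\chi(E')=\chi(E)$, then the complement of $\Phi_1$ in $E'$ consists of annuli. Every corner of $E'$ is therefore freely homotopic to a corner of $E$, and hence equal to one, by Lemma~\ref{lem:faces}(iii). This is impossible, as $E'$ has at least two corners and shares at most one with $E$.

If $\chi(E')<\chi(E)$, then $E=T_i$ for some $i$, and $E'$ is $P^-$ or $P^+$. The product homotopes $a_i$ into $E'$, contrary to Lemma~\ref{lem:faces}(ii).
\end{proof}

\section{Examples of unstable $3$-manifold groups}\label{sec:ex}

\subsection{Gluing the faces}

Give the faces the boundary orientation. Choose orientation-reversing homeomorphisms
\[\vp\colon P^+\to P^-,\qquad \vp_i\colon T_i\to T_{\bar i},\qquad\text{with }\vp_{\bar i}=\vp_i^{-1}.\]
We label each boundary circle of a face by the adjacent corner. We require that $\vp$ sends $c_i^+$ to $c_i^-$, and $c_0$ to $c_0$ if $\kappa=1$. We require that $\vp_i$ sends $c_i^\pm$ to $c_{\bar i}^\pm$.

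Compose these maps with high powers of pseudo-Anosov maps that preserve each boundary circle. By Theorem~\ref{te:MM} and Lemma~\ref{lem:annuli}, we can arrange that
\begin{equation}\label{eq:generic}
\vp(\aaa(P^+))\cap\aaa(P^-)=\emptyset,\qquad\vp_i(\aaa(T_i))\cap\aaa(T_{\bar i})=\emptyset\quad(i\in I).
\end{equation}
After an isotopy, we may also assume that $\vp_i(q_i)=q_{\bar i}$.

Let $M^\circ$ be the compact orientable $3$-manifold obtained from $V$ by these gluings. Its boundary consists of tori made of corner annuli. For each pair $\{i,\bar i\}$ there is one torus $\Theta_i=\Theta_{\bar i}$, made of the four annuli of $c_i^-$, $c_i^+$, $c_{\bar i}^+$, $c_{\bar i}^-$ in this cyclic order. If $\kappa=1$, the annulus of $c_0$ closes up to one more torus.

\begin{p}\label{p:hyp}
The interior of $M^\circ$ has a complete hyperbolic metric of finite volume.
\end{p}
\begin{proof}
We check the hypotheses of Theorem~\ref{te:Th}. The handlebody $V$ is irreducible and its faces are $\pi_1$-injective. Hence $M^\circ$ is irreducible, and $\pi_1M^\circ$ is the fundamental group of a graph of groups with one vertex group $H$ and $d/2+1$ loops.

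The action on the Bass--Serre tree is minimal, and the tree is not a line. So a cyclic normal subgroup of $\pi_1M^\circ$ fixes the whole tree. It is then normal in the non-abelian free group $H$, and therefore trivial. Thus $M^\circ$ is not Seifert fibred.

Let $\Theta$ be an incompressible torus in $M^\circ$. Isotope it to meet the glued faces transversely in the least possible number of circles. This number is positive, because $H$ is free. By minimality, the circles are essential in $\Theta$ and in the faces, and they cut $\Theta$ into annuli that are essential in $(V,\ee)$; see~\cite{Wa}.

Each circle bounds such an annulus on both sides of its face. By~\eqref{eq:generic}, it is peripheral in that face. We may therefore isotope $\Theta$ so that all the circles lie in a collar of $\partial M^\circ$.

By Lemma~\ref{lem:faces}(iii), the two ends of each annulus are parallel to the same corner $c$. Since $c$ is not a proper power, $\langle c\rangle$ is its own normaliser in the free group $H$. As $V$ is aspherical, the annulus can be homotoped, relative to its boundary, into a neighbourhood of the corner annulus of $c$. Hence $\Theta$ is homotopic into $\partial M^\circ$, and so it is boundary parallel~\cite{Wa}.
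\end{proof}

\subsection{Filling the tori}

On $\Theta_i$, let $\mu_i$ be a simple closed curve that crosses each of the four annuli once, and let $\nu_i$ be the core of one of the annuli. For every integer $N$, the slope $\mu_i+N\nu_i$ is again represented by a curve that crosses each annulus once.

Let $M_N$ be obtained from $M^\circ$ by filling each of the $d/2$ tori $\Theta_i$ along this slope. By Proposition~\ref{p:hyp} and Theorem~\ref{te:Th}, for large $N$ the interior of $M_N$ is hyperbolic of finite volume, with $\kappa$ cusps.

\begin{p}\label{p:red}
The group $\Gamma=\pi_1(M_N,o)$ is $(I,k)$-redundant.
\end{p}
\begin{proof}
We compose loops from right to left. Let $G$, $G_-$, $G_i$ be the images in $\Gamma$ of $H$, $H_-$, $H_i$. Then $G$ is finitely generated, and (R4) follows from Proposition~\ref{p:gen}.

Let $t$ be the loop given by a path in $V$ from $o$ to $\vp^{-1}(o)\in P^+$. Let $g_i$ be the loop that follows the base path to $q_i$, crosses the glued face to $q_{\bar i}$, and returns to $o$ along the base path of $q_{\bar i}$. Thus $g_{\bar i}=g_i^{-1}$. These loops are the stable letters of the graph of groups. The gluings give
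\[t^{-1}G_-t\leqslant G,\qquad g_iG_ig_i^{-1}=G_{\bar i}\leqslant G.\]
This is (R2).

Read the filling curve on $\Theta_i$, starting in the annulus of $c_i^-$ and moving towards $P^-$. It leaves $V$ through $P^-$, $T_i$, $P^+$ and $T_{\bar i}$, in this order. Slide each crossing point along its face to the point used in the corresponding stable letter. For the last crossing, which returns through $T_i$, slide along the boundary circle containing $q_i$. The filling relation becomes
\begin{equation}\label{eq:square}
g_i^{-1}\gamma_1\,t\,\gamma_2\,g_i\,\gamma_3\,t^{-1}\gamma_4=1,\qquad\gamma_1,\gamma_2,\gamma_3,\gamma_4\in G.
\end{equation}
The loop $\gamma_4$ lies in the union of $P^-$ and the corner annulus of $c_i^-$, so $\gamma_4\in G_-$. Therefore
\[g_it=\gamma_1\,t\,\gamma_2\,g_i\,\gamma_3\,(t^{-1}\gamma_4t)\in G\,t\,G\,g_i\,G.\]
This argument applies to every $i\in I$, and it proves (R3).

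Finally, killing $H$ in $\pi_1M^\circ$ leaves the free product $\ff_I*\zz$ on the stable letters. By~\eqref{eq:square}, the filling relators map to commutators of $t$ with the $g_i$. This gives the homomorphism required in (R1).
\end{proof}

\begin{te}\label{te:main}
There are infinitely many closed orientable hyperbolic $3$-manifolds, and infinitely many orientable hyperbolic $3$-manifolds of finite volume with one cusp, whose fundamental groups are not very flexibly stable in permutations.
\end{te}
\begin{proof}
Take the manifolds $M_N$ for large $N$, with $\kappa=0$ and $\kappa=1$ respectively. Their groups are not very flexibly stable, by Proposition~\ref{p:red} and Theorem~\ref{te:criterion}. By Theorem~\ref{te:Th}, the length of the shortest closed geodesic in $M_N$ tends to zero. So infinitely many of these manifolds are distinct.
\end{proof}

\section{Further results and questions}\label{sec:open}

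\subsection{Commensurability}

Very flexible stability passes to subgroups of finite index~\cite[Lemma~3.3]{Io}. The converse follows by coinduction. It may well be known, and we include the short proof.

\begin{lemma}\label{lem:coind}
Let $\Gamma_0$ have finite index in $\Gamma$. If $\Gamma_0$ is very flexibly stable in permutations, then so is $\Gamma$.
\end{lemma}
\begin{proof}
Let $\theta_n\colon\Gamma\to\Sym(X_n)$ be an almost action. We may assume that $\theta_n(1)$ is the identity. Let $Z_n\supseteq X_n$ be finite $\Gamma_0$-sets that correct its restriction to $\Gamma_0$.

Let $Y_n$ be the finite set of maps $f\colon\Gamma\to Z_n$ with $f(h\delta)=hf(\delta)$ for all $h\in\Gamma_0$ and $\delta\in\Gamma$. The group $\Gamma$ acts on $Y_n$ by $(\gamma f)(\delta)=f(\delta\gamma)$.

Choose a set $R\ni1$ of representatives for $\Gamma_0\backslash\Gamma$. For $x\in X_n$, define $f_x\in Y_n$ by $f_x(r)=\theta_n(r)x$ for $r\in R$. The map $x\mapsto f_x$ is injective, since $f_x(1)=x$.

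Given $\gamma\in\Gamma$ and $r\in R$, write $r\gamma=hr'$ with $h\in\Gamma_0$ and $r'\in R$. For all but $o(|X_n|)$ points $x$,
\[(\gamma f_x)(r)=h\,\theta_n(r')x=\theta_n(h)\theta_n(r')x=\theta_n(r)\theta_n(\gamma)x=f_{\theta_n(\gamma)x}(r).\]
Since $R$ is finite, the sets $Y_n$ form a correction of $(\theta_n)_n$.
\end{proof}

\begin{cor}\label{cor:comm}
No group commensurable with one of the groups in Theorem~\ref{te:main} is very flexibly stable in permutations.
\end{cor}

Every hyperbolic $3$-manifold of finite volume has a finite cover that fibres over the circle~\cite{Ag08,Ag13,Wi}. We obtain the statement on mapping tori announced in the introduction.

\begin{cor}
There are a closed orientable surface $\Sigma$ and a pseudo-Anosov map $\phi$ such that $\pi_1\Sigma\rtimes_\phi\zz$ is not very flexibly stable in permutations. There is also a group $\ff_r\rtimes\zz$ that contains no copy of $\ff_2\times\zz$ and is not very flexibly stable in permutations.
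\end{cor}

\subsection{Open questions}

Our manifolds are built for the purpose, and the proof does not cover every hyperbolic $3$-manifold.

\begin{qu}
Is there a hyperbolic $3$-manifold of finite volume whose fundamental group is very flexibly stable in permutations?
\end{qu}

By Theorem~\ref{te:criterion} and~\cite[Lemma~3.3]{Io}, the answer is negative if every such manifold has a finite cover with $(I,k)$-redundant fundamental group.

A group is \emph{weakly stable}~\cite{AP15} if every almost action that is asymptotically free has a correction on the same sets. The almost actions used here are trivial on $G$, so they do not settle the next question.

\begin{qu}
Are the groups $\pi_1M_N$ weakly stable in permutations?
\end{qu}

\begin{thebibliography}{CMS01}

\bibitem[Ag08]{Ag08} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

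\bibitem[AP15]{AP15} G. Arzhantseva and L. P\u aunescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. \textbf{269} (2015), 745--757.

\bibitem[AP23]{AP} G. Arzhantseva and L. P\u aunescu, \emph{Constraint stability in permutations and action traces}, arXiv:2304.07656.

\bibitem[BL20]{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. \textbf{278} (2020), 108298.

\bibitem[BLT19]{BLT} O. Becker, A. Lubotzky and A. Thom, \emph{Stability and invariant random subgroups}, Duke Math. J. \textbf{168} (2019), 2207--2234.

\bibitem[CMS01]{CMS} A. Clementi, A. Monti and R. Silvestri, \emph{Selective families, superimposed codes, and broadcasting on unknown radio networks}, Proc. 12th ACM--SIAM Symposium on Discrete Algorithms (2001), 709--718.

\bibitem[FW26]{FW} F. Fournier-Facio and R. Willett, \emph{The Local Lifting Property, Property FD, and stability of approximate representations}, arXiv:2603.18456.

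\bibitem[GS23]{GS} M. Gerasimova and K. Shchepin, \emph{Stability of amalgamated free products and HNN extensions}, arXiv:2305.08720.

\bibitem[Io20]{Io} A. Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. \textbf{279} (2020), 108729.

\bibitem[JS79]{JS} W. Jaco and P. Shalen, \emph{Seifert fibered spaces in $3$-manifolds}, Mem. Amer. Math. Soc. \textbf{21} (1979), no. 220.

\bibitem[Jo79]{Jo} K. Johannson, \emph{Homotopy equivalences of $3$-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[KG85]{KG} J. Koml\'os and A. Greenberg, \emph{An asymptotically fast nonadaptive algorithm for conflict resolution in multiple-access channels}, IEEE Trans. Inform. Theory \textbf{31} (1985), 302--306.

\bibitem[KT19]{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, arXiv:1901.03963.

\bibitem[LL23]{LL} N. Lazarovich and A. Levit, \emph{Virtually free groups are stable in permutations}, Groups Geom. Dyn. \textbf{17} (2023), 1417--1434.

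\bibitem[LLM]{LLM} N. Lazarovich, A. Levit and Y. Minsky, \emph{Surface groups are flexibly stable}, J. Eur. Math. Soc. \textbf{27}; arXiv:1901.07182.

\bibitem[Lu94]{Lu} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progress in Math. 125, Birkh\"auser, 1994.

\bibitem[MM99]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999), 103--149.

\bibitem[SS96]{SS} M. Sipser and D. Spielman, \emph{Expander codes}, IEEE Trans. Inform. Theory \textbf{42} (1996), 1710--1722.

\bibitem[So02]{So} T. Soma, \emph{Volume of hyperbolic $3$-manifolds with iterated pseudo-Anosov amalgamations}, Geom. Dedicata \textbf{90} (2002), 183--200.

\bibitem[Th82]{Th} W. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. \textbf{6} (1982), 357--381.

\bibitem[Wa68]{Wa} F. Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

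\bibitem[Wi21]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.

\end{thebibliography}
\end{document}
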